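\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\mathbb G}
\newcommand{\cC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\0}{{\bar 0}}
\newcommand{\1}{{\bar 1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\pd}{pd}

\begin{document}
\title{Detection and support for finite supergroup schemes}
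\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a detection theorem for an arbitrary finite supergroup scheme over a field of characteristic $p\ge3$. After field extension, projectivity of modules and nilpotence of cohomology classes are detected on central extensions of elementary supergroup schemes by powers of $\mu_p$. This removes the unipotence hypothesis from a theorem of Benson, Iyengar, Krause and Pevtsova. For every infinitesimal supergroup scheme, we identify the cohomological support varieties with the rank varieties of Drupieski and Kujawa. We obtain the tensor product property and classify the thick tensor ideals of the stable category.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Detection theorems}
For a finite group, Quillen \cite{Qu71} and Chouinard \cite{Ch76} showed that elementary abelian $p$-subgroups detect nilpotence in mod $p$ cohomology and projectivity of modules. Analogous theorems were proved for infinitesimal group schemes by Suslin, Friedlander and Bendel \cite{SFB97}, for unipotent ones by Bendel \cite{Be01}, and for all finite group schemes by Suslin \cite{Su06}. They underlie the description of support varieties and the classification of tensor ideals \cite{FP07,BIKP18}.

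\subsection{Finite supergroup schemes}
Let $G$ be a finite supergroup scheme over a field $k$ of characteristic $p\ge3$. Its cohomology is finitely generated by a theorem of Drupieski \cite{Dr16}. Hence there are a cohomological variety $|G|$ and support varieties $|G|_M\subset|G|$.

These are well understood when $G$ is \emph{unipotent}. Benson, Iyengar, Krause and Pevtsova introduced the elementary supergroup schemes and proved that they detect nilpotence and projectivity \cite{BIKP21a}. They went on to classify the localizing subcategories \cite{BIKP21b,BIKP22}. For $G$ unipotent and infinitesimal of height $\le r$, Drupieski and Kujawa \cite{DK21} identified $|G|$ with the variety $V_r(G)$ of Hopf superalgebra homomorphisms $P_r\to kG$, where
\[
P_r=k[u_0,\ldots,u_{r-1},v]/(u_0^p,\ldots,u_{r-2}^p,\ u_{r-1}^p+v^2).
\]
They also identified $|G|_M$ with a rank variety $V_r(G)_M$.

These papers leave open the non-unipotent case, which includes the Frobenius kernels of the classical supergroups. For $G=GL_{m|n(r)}$, a finite surjective morphism $|G|\to V_r(G)$ was constructed in \cite{DK19}. The ingredient missing for a complete description is a detection theorem. Here the unipotent subgroups do not suffice: the first Frobenius kernel of $Q(1)$ has no nontrivial unipotent subgroup, yet its trivial module is not projective. The purpose of this paper is to supply the missing theorem.

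\subsection{Main results}
Call a finite supergroup scheme $E$ \emph{quasi-elementary} if it has a central subgroup $T\cong\mu_p^e$, $e\ge0$, such that $E/T$ is elementary.

\begin{alphatheorem}[Theorem \ref{thm:detection}]\label{A}
Let $G$ be any finite supergroup scheme over $k$. Let $K$ run over the algebraically closed extensions of $k$, and $E$ over the quasi-elementary subgroups of $G_K$.
\begin{enumerate}
\item A $G$-module $M$, of any dimension, is projective if and only if every $M_K|_E$ is projective.
\item A homogeneous class $z\in H^*(G,k)$ is nilpotent if and only if every $z_K|_E$ is nilpotent.
\end{enumerate}
\end{alphatheorem}

The rank $e$ cannot be bounded independently of $G$; see Example \ref{ex:necessary}. In the next two theorems $k$ is algebraically closed and modules are finite dimensional.

\begin{alphatheorem}[Theorem \ref{thm:variety}]\label{B}
Let $G$ be any infinitesimal supergroup scheme of height $\le r$. The natural map $\Psi_G:V_r(G)\to|G|$ is a homeomorphism, and it takes $V_r(G)_M$ onto $|G|_M$.
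\end{alphatheorem}

For example, the cohomological variety of a finite dimensional restricted Lie superalgebra $\g$ is homeomorphic to
\[
\{(\alpha,\beta)\in\g_\0\times\g_\1\mid[\alpha,\beta]=0,\ \alpha^{[p]}+\tfrac12[\beta,\beta]=0\}.
\]
The Frobenius kernels of $GL_{m|n}$ and $Q(n)$ are treated in Corollary \ref{cor:examples}.

\begin{alphatheorem}[Corollary \ref{cor:tensor}, Theorem \ref{thm:ideals}]\label{C}
Let $G$ be any infinitesimal supergroup scheme. Then
\begin{enumerate}
\item $|G|_{M\otimes N}=|G|_M\cap|G|_N$;
\item support gives a bijection from the thick tensor ideals of the stable category of $G$ to the specialization closed subsets of $\Proj H(G,k)$.
\end{enumerate}
\end{alphatheorem}

For group schemes, the passage to unipotent subgroups uses the action on a flag variety, following Quillen \cite{Qu71}; see \cite{SFB97,Su06}. Our reduction is modeled on that method, but full flags are of no use here, as the example of $Q(1)$ shows. We use instead the familiar fact that the structure sheaf of the projective superspace of $W$ has cohomology $k$ when $\dim W_\0>\dim W_\1$. It yields detection on the stabilizers of nonzero even vectors in such a module $W$.

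The key point is that this one reduction suffices. If it never produces proper subgroups, then every nontrivial simple module $S$ has $\dim S_\0=\dim S_\1$. An extension of $k$ by $S$ then satisfies the inequality, and so it must split. Thus the principal block is the group algebra of a unipotent quotient, to which \cite{BIKP21a} applies. A related use of homogeneous superspaces in characteristic zero appears in work of Serganova and Sherman \cite{SS22}.

We use the unipotent theorems and the characteristic classes of \cite{DK19} as inputs. The statements needed are recalled in Theorems \ref{thm:BIKP} and \ref{thm:DK} and in \S\ref{sub:ideals}. We do not treat the analogue of Theorem \ref{C} for disconnected $G$.

\subsection{The organization}
Section 2 establishes detection on stabilizers of vectors. In Section 3, we determine the structure of the supergroup schemes for which this gives no reduction, and prove Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in Section 4. The appendix contains a lifting result for homomorphisms from $P_r$, which is needed in Section 4.

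\section{Reduction to stabilizers}

From now on $k$ is algebraically closed of characteristic $p\ge3$. This is harmless for Theorem \ref{A}, since projectivity and nilpotence may be tested after field extension. The letter $K$ always denotes an algebraically closed extension of $k$.

\subsection{Conventions}
Let $G$ be a finite supergroup scheme, with coordinate superalgebra $k[G]$ and group superalgebra $kG=k[G]^*$. Modules are supermodules, homomorphisms are even, $\Pi$ is the parity shift, and subgroups are closed subsupergroup schemes. Cohomology and $\End(M)$ include elements of both parities. We write $G_\ev$ for the largest purely even subgroup. The supergroup $G$ is \emph{unipotent} if its only simple modules are the trivial modules $k$ and $\Pi k$.

We use the following standard facts for a subgroup $H\subset G$; see \cite{Ma05,MZ11,Ma12}.
\begin{enumerate}
\item[(F1)] The algebra $kG$ is Frobenius, so projective and injective modules coincide. It is free over $kH$, and $kG\cong kG_\ev\otimes\Lambda(\Lie(G)_\1)$ as a $kG_\ev$-module.
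\item[(F2)] The quotient sheaf $G/H$ is $\Spec k[G]^H$, and $G\to G/H$ is faithfully flat. Hence $\Ind_H^G$ is exact, and every $G$-equivariant $k[G/H]$-module is induced from $H$.
\item[(F3)] The Hopf subsuperalgebras of $k[G]$ are the $k[G/T]$ with $T$ normal.
\item[(F4)] If $k$ is an injective $G$-module, then $G$ is purely even, $G^0$ is diagonalizable, and $G/G^0$ has order prime to $p$.
\end{enumerate}
The last fact is Masuoka's extension \cite{Ma12} of Nagata's theorem.

\subsection{Equivariant modules}
\begin{definition}
A nonempty class $\cC$ of $G$-modules is admissible if it is closed under isomorphisms, direct summands and filtered colimits, and contains the third term of a short exact sequence whenever it contains the other two.
\end{definition}

Let $G$ act on a commutative superalgebra $R$. A $K$-point $x:R\to K$ has a stabilizer $G_x\subset G_K$. We regard $G_K$-modules as $G$-modules by restriction of scalars.

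\begin{lemma}\label{lem:devissage}
Suppose that $R$ is a finite module over a noetherian subalgebra $B\subset R_\0^G$. Let $\cC$ be an admissible class which contains $\Ind_{G_x}^{G_K}N$ for all $K$, all $K$-points $x$ of $R$, and all $G_x$-modules $N$. Then $\cC$ contains every $G$-equivariant $R$-module.
\end{lemma}

\begin{proof}
Suppose not. Choose an ideal $J\subset B$ which is maximal among those annihilating some equivariant module $N\notin\cC$. If $a,b\notin J$ and $ab\in J$, then $aN$ and $N/aN$ are annihilated by larger ideals, so $N\in\cC$. Hence $J$ is prime.

Let $\kappa$ be the fraction field of $B/J$. The kernel and cokernel of $N\to N\otimes_B\kappa$ are filtered unions of equivariant submodules annihilated by ideals larger than $J$. They lie in $\cC$, so $N\otimes_B\kappa\notin\cC$. Put $K=\bar\kappa$. Since $N\otimes_B\kappa$ is a direct summand of $N'=N\otimes_BK$, we have $N'\notin\cC$.

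Now $N'$ is a $G_K$-equivariant module over the finite dimensional $K$-superalgebra $R'=R\otimes_BK$. For each of the finitely many points $x$ of $R'$, the orbit map $G_K/G_x\to\Spec R'$ is a monomorphism of finite superschemes, hence a closed immersion. Its ideal $I_x$ is $G_K$-stable and lies in the maximal ideal of $x$. Therefore $\prod_xI_x$ is nilpotent. It follows that $N'$ has a finite filtration in which each quotient is an equivariant module over some $R'/I_x=K[G_K/G_x]$. These quotients are induced by (F2). Thus $N'\in\cC$, a contradiction.
\end{proof}

\subsection{A resolution of the trivial module}
Let $W$ be a $G$-module of dimension $m|n$. Its superalgebra of polynomial functions
\[
A=S(W^*)=k[x_1,\ldots,x_m]\otimes\Lambda(\xi_1,\ldots,\xi_n)
\]
is $\Z$-graded with $x_i,\xi_j$ in degree one, and $G$ preserves the grading. The $K$-points of $A$ are the even vectors of $W_K$.

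\begin{lemma}\label{lem:cech}
There are even homogeneous invariants $f_1,\ldots,f_t\in A$ of positive degree such that $A$ is finite over $k[f_1,\ldots,f_t]$. If $m>n$, then the degree zero part of the \v Cech complex
\begin{equation}\label{eq:cech}
0\to A\to\bigoplus_iA_{f_i}\to\bigoplus_{i<j}A_{f_if_j}\to\cdots\to A_{f_1\cdots f_t}\to0
\end{equation}
is an exact sequence of $G$-modules with first term $k$.
\end{lemma}

\begin{proof}
The augmentation ideal of $k[G^0]$ is nilpotent. So for a large power $q$ of $p$, the elements $x_i^q$ are $G^0$-invariant. Take for the $f_j$ the nonzero non-leading coefficients of the polynomials $\prod_{g\in G/G^0}(X-g\cdot x_i^q)$. Then each $x_i$ is integral over $k[f_1,\ldots,f_t]$, which gives the first statement.

The ideals $(f_1,\ldots,f_t)$ and $(x_1,\ldots,x_m)$ of the noetherian ring $A_\0$ have the same radical. Hence the cohomology of \eqref{eq:cech} is the local cohomology of $A$ along $(x_1,\ldots,x_m)$. It is concentrated in cohomological degree $m$, where it equals
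\[
(x_1\cdots x_m)^{-1}k[x_1^{-1},\ldots,x_m^{-1}]\otimes\Lambda(\xi_1,\ldots,\xi_n).
\]
This space lies in degrees $\le n-m<0$.
\end{proof}

\begin{proposition}\label{prop:stabilizers}
Let $W$ be a finite dimensional $G$-module with $\dim W_\0>\dim W_\1$. Let $w$ run over the nonzero even vectors of $W_K$, for all $K$.
\begin{enumerate}
\item A $G$-module $M$ is projective if every $M_K|_{G_w}$ is projective.
\item A homogeneous class $z\in H^*(G,k)$ is nilpotent if every $z_K|_{G_w}$ is nilpotent.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), let $\cC$ consist of the modules $N$ such that $M\otimes N$ is projective. This class is admissible because $kG$ is Frobenius. It contains all modules induced from the $G_w$, since
\[
M\otimes_k\Ind_{G_w}^{G_K}N\cong\Ind_{G_w}^{G_K}(M_K\otimes_KN)
\]
and induction preserves injective modules.

For (2), let $\cC$ consist of the $N$ such that $z$ acts locally nilpotently on $H^*(G,N)$. This class is admissible by the long exact sequence and because cohomology commutes with filtered colimits. It contains all modules induced from the $G_w$, since $z$ acts on $H^*(G,\Ind_{G_w}^{G_K}N)\cong H^*(G_w,N)$ through its restriction.

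In both cases we must show that $k\in\cC$. Let $f$ be a nonempty product of the $f_i$. The $K$-points of $A_f$ are nonzero vectors, and $A_f$ is finite over $k[f_1,\ldots,f_t]_f$. By Lemma \ref{lem:devissage}, the class $\cC$ contains $A_f$, and hence its degree zero summand. The exact sequence of Lemma \ref{lem:cech} now gives $k\in\cC$.
\end{proof}

\section{The detection theorem}

\subsection{Elementary and quasi-elementary supergroup schemes}
We first recall the Hopf superalgebra $P_r$ from \cite{DK19,DK21}. As an ordinary algebra it is the commutative algebra displayed in the introduction. The $u_i$ are even, and $v$ is odd and primitive. For $\ell=\sum_{i<r}\ell_ip^i$ with $0\le\ell_i<p$, put $\gamma_\ell=\prod_iu_i^{\ell_i}/\ell_i!$. The coproduct is given by
\[
\Delta(\gamma_\ell)=\sum_{i+j=\ell}\gamma_i\otimes\gamma_j\qquad(0\le\ell<p^r).
\]
Thus $P_r/(v)=k\Ga_{a(r)}$. Let $\mathbb M_{r;s}$ be the supergroup scheme with group superalgebra $P_r/(u_{r-1}^{p^s})$, where $r,s\ge1$.

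\begin{definition}
A finite supergroup scheme is elementary \cite{BIKP21a} if it is a quotient of some $\mathbb M_{r;s}\times(\Z/p)^t$. It is quasi-elementary if it has a central subgroup $T\cong\mu_p^e$, $e\ge0$, with elementary quotient.
\end{definition}

An elementary supergroup scheme is unipotent, and the odd part of its Lie superalgebra has dimension at most one.

\begin{theorem}[\cite{BIKP21a}]\label{thm:BIKP}
Let $U$ be a finite unipotent supergroup scheme. A $U$-module is projective, or a homogeneous class in $H^*(U,k)$ is nilpotent, if and only if this holds after restriction to every elementary subgroup of every $U_K$.
\end{theorem}

\subsection{The fixed vector property}
\begin{definition}
We say that $G$ has the fixed vector property if every finite dimensional $G$-module $W$ with $\dim W_\0>\dim W_\1$ contains a nonzero even $G$-invariant vector.
\end{definition}

\begin{lemma}\label{lem:block}
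If $G$ has the fixed vector property, then it has an infinitesimal diagonalizable normal subgroup $T$ such that $G/T$ is unipotent.
\end{lemma}

\begin{proof}
Let $S$ be a nontrivial simple module. Neither $S$ nor $\Pi S$ has nonzero invariants, so
\begin{equation}\label{eq:balanced}
\dim S_\0=\dim S_\1.
\end{equation}
In any extension $0\to S\to W\to k\to0$ we therefore have $\dim W_\0=\dim W_\1+1$. Thus $W$ has a nonzero even invariant. It does not lie in $S$, so the extension splits. Applying this also to $\Pi S$, $S^*$ and $\Pi S^*$, we see that all extensions between a trivial and a nontrivial simple module split, in either direction. Hence every finite dimensional module decomposes as $M=M'\oplus M''$, where all composition factors of $M'$ are trivial and none of $M''$ are.

Apply this to the regular module. The summand $k[G]'$ is the span of the matrix coefficients of the modules with trivial composition factors. Such modules are closed under tensor products and duals, so $k[G]'$ is a Hopf subsuperalgebra. By (F3) it equals $k[G/T]$ for a normal subgroup $T$, and $G/T$ is unipotent.

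The module $k[G]$ is injective over $T$, and $T$ acts trivially on its nonzero summand $k[G/T]$. So $k$ is injective over $T$, and (F4) applies to $T$. Finally, \eqref{eq:balanced} shows that the finite group $G/G^0$ has no nontrivial simple representation. It is therefore a $p$-group, and its subgroup $T/T^0$ is trivial.
\end{proof}

\begin{lemma}\label{lem:central}
Let $G$ have the fixed vector property, and let $T$ be as in Lemma \ref{lem:block}. If $G/T$ is elementary, then $G$ is quasi-elementary.
\end{lemma}

\begin{proof}
Since $T$ is purely even, $\Lie(G)_\1$ embeds equivariantly in $\Lie(G/T)_\1$. It is thus spanned by one element $\beta$, possibly zero, and $G_\ev$ acts on it through a unipotent group. Hence $G_\ev$ fixes $\beta$. By (F1), we have $\beta a=a\beta$ for all $a\in kG$.

The subalgebra $k[\beta]$ is therefore the group superalgebra of a normal subgroup $N$, and $G/N$ is purely even. By \eqref{eq:balanced}, the group $G/N$ is unipotent, so $T\subset N$. Consequently $kT\subset kN_\ev=k[\beta^2]$. This algebra is central in $kG$ and is generated by a primitive element. So $T$ is central and has height $\le1$, which gives $T\cong\mu_p^e$.
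\end{proof}

\subsection{Detection on quasi-elementary subgroups}
\begin{theorem}\label{thm:detection}
Let $G$ be a finite supergroup scheme. A $G$-module $M$ is projective, or a homogeneous class $z\in H^*(G,k)$ is nilpotent, if and only if this holds after restriction to every quasi-elementary subgroup of every $G_K$.
\end{theorem}

\begin{proof}
Only sufficiency needs proof. We use induction on $\dim kG$, over all algebraically closed fields at once. By induction, $M_K$ is projective (resp.\ $z_K$ is nilpotent) on every proper subgroup of every $G_K$. There are three cases.

(1) Suppose that some $G_K$ fails to have the fixed vector property. We may replace $k$ by $K$. Choose $W$ with $\dim W_\0>\dim W_\1$ and no nonzero even invariants. Invariants commute with field extension, so all stabilizers in Proposition \ref{prop:stabilizers} are proper. That proposition gives the result.

In the remaining cases every $G_K$ has the fixed vector property. Choose $T\subset G$ by Lemma \ref{lem:block}, and put $U=G/T$.

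(2) Suppose that some $U_K$ is elementary. Then $G_K$ is quasi-elementary by Lemma \ref{lem:central}, and the result holds by hypothesis.

(3) Suppose that no $U_K$ is elementary. The preimage $E\subset G_K$ of an elementary subgroup $\bar E\subset U_K$ is then proper. The functor of $T$-invariants is exact and preserves injectives. In particular, inflation gives isomorphisms
\[
H^*(U,k)\cong H^*(G,k),\qquad H^*(\bar E,K)\cong H^*(E,K),
\]
compatible with restriction. So $z$ is nilpotent by Theorem \ref{thm:BIKP}.

For a simple $G$-module $S$, consider the $U$-module $(S^*\otimes M)^T$. Its extension to $K$ is injective over every $\bar E$, because $M_K$ is injective over $E$. It is thus injective by Theorem \ref{thm:BIKP}, and
\[
\Ext^1_G(S,M)=H^1(U,(S^*\otimes M)^T)=0.
\]
As this holds for all simple $S$, the module $M$ is injective, hence projective.
\end{proof}

\begin{example}\label{ex:necessary}
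Let $G=(Q(1)_{(1)})^e$. Its Lie superalgebra has an odd basis $v_1,\ldots,v_e$ and an even basis $h_i=v_i^2$, with $h_i^{[p]}=h_i$ and $[v_i,v_j]=0$ for $i\ne j$. Here $G_\ev=\mu_p^e$, and $H^*(G,k)=k[y_1,\ldots,y_e]$ with $y_i$ dual to $v_i$. The class
\[
z=\prod_{0\ne c\in\mathbb F_p^e}(c_1y_1^2+\cdots+c_ey_e^2)
\]
is not nilpotent. Let $E\subset G_K$ be quasi-elementary, with $\Lie(E)_\1$ spanned by $\beta=\sum b_iv_i$. If $z|_E\ne0$, then the $b_i^2$ are linearly independent over $\mathbb F_p$. In that case $\beta^2=\sum b_i^2h_i$ generates $\Lie(\mu_p^e)$ under the $p$-map, so $E\supset\mu_p^e$. Thus every value of $e$ is needed in Theorem \ref{thm:detection}.
\end{example}

\section{Support varieties for infinitesimal supergroup schemes}

In this section $G$ is infinitesimal of height $\le r$. Modules are finite dimensional unless stated otherwise.

\subsection{Cohomological and rank varieties}
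The commutative graded algebra
\[
H(G,k)=H^{\mathrm{even}}(G,k)_\0\oplus H^{\mathrm{odd}}(G,k)_\1
\]
is finitely generated, and $H^*(G,M)$ is a finite module over it \cite{Dr16}. Its maximal spectrum $|G|$ is a cone with vertex $0$. The support $|G|_M$ is the zero set of the annihilator of $\Ext^*_G(M,M)$. Supports commute with field extension and have the following formal properties; see \cite{BPW21}.
\begin{enumerate}
\item[(S1)] $M$ is projective if and only if $|G|_M\subset\{0\}$. Moreover $|G|_{M\oplus N}=|G|_M\cup|G|_N$, $|G|_{M\otimes N}\subset|G|_M\cap|G|_N$, and $|G|_{\End(M)}=|G|_M$.
\item[(S2)] For $H\subset G$, the map $|H|\to|G|$ is finite and sends $|H|_M$ into $|G|_M$.
\item[(S3)] For each closed cone $Z\subset|G|$ there is a module $L$, a tensor product of Carlson modules, with $|G|_{M\otimes L}=|G|_M\cap Z$ for all $M$.
\end{enumerate}

We next recall the constructions of \cite{DK21}. The set $V_r(G)$ of Hopf superalgebra homomorphisms $\phi:P_r\to kG$ is an affine variety, with coordinates given by the $\phi(u_i)$ and $\phi(v)$. It is a cone, in which $u_i$ has weight $2p^i$ and $v$ has weight $p^r$.

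Write $u=u_{r-1}$ and $P=k[u,v]/(u^p+v^2)\subset P_r$. Then $H(P,k)=k[y]$, where $y$ is dual to $v$. Restriction along $\phi|_P$, followed by $y\mapsto1$, is a point $\Psi_G(\phi)\in|G|$. This defines a morphism
\[
\Psi_G:V_r(G)\to|G|.
\]
It is natural in $G$, commutes with field extension, and its comorphism multiplies degrees by $p^r$. The rank variety of $M$ is
\[
V_r(G)_M=\{\phi\in V_r(G)\mid\pd_P(\phi^*M)=\infty\}.
\]

\begin{theorem}[Drupieski--Kujawa]\label{thm:DK}\
\begin{enumerate}
\item \cite{DK21} If $G$ is unipotent, then $\Psi_G$ is a homeomorphism, $\Psi_G^{-1}(|G|_M)=V_r(G)_M$, and $V_r(G)_{M\otimes N}=V_r(G)_M\cap V_r(G)_N$.
\item \cite{DK19} If $G=GL_{m|n(r)}$, then $V_r(G)$ is the set of $P_r$-module structures on $k^{m|n}$. The characteristic classes define a morphism from $|G|$ to this variety of tuples of matrices, whose composite with $\Psi_G$ is the $r$th Frobenius morphism.
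\end{enumerate}
\end{theorem}

Part (2) is formulated in \cite{DK19} for multiparameter supergroups. These include the supergroups with group superalgebra $P_r/(f(u))$, where $f$ is a nonzero inseparable $p$-polynomial. Every $\phi$ factors through one of them, because the elements $\phi(u)^{p^i}$, $i\ge1$, are linearly dependent.

Every $G$ embeds in some $GL_{m|n(r)}$. So (2) and naturality show that
\begin{equation}\label{eq:injective}
\Psi_G\text{ is injective, over any algebraically closed field.}
\end{equation}

\subsection{Central extensions}
\begin{lemma}\label{lem:inflation}
Let $T\subset E$ be central and diagonalizable, and put $\bar E=E/T$. Inflation identifies $|E|$ with $|\bar E|$, and $|E|_M=|\bar E|_{\End(M)^T}$. In particular, $|E|_M=|\bar E|_M$ if $T$ acts trivially on $M$.
\end{lemma}

\begin{proof}
Put $R=\End(M)^T$. We have $H^*(E,k)=H^*(\bar E,k)$ and $\Ext_E^*(M,M)=H^*(\bar E,R)$. So $|E|_M$ is defined by the kernel of $H(\bar E,k)\to H^*(\bar E,R)$. The left multiplication map $R\to\End(R)$ is split by evaluation at $1$. Hence this is also the kernel of $H(\bar E,k)\to H^*(\bar E,\End(R))$, which defines $|\bar E|_R$.
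\end{proof}

Fix $\phi\in V_r(G)$, and let $C\subset G$ be the subgroup with $kC=\phi(P_r)$. The algebra $kC$ is commutative. Thus $C_\ev=T\times U$ with $T$ diagonalizable and $U$ unipotent, $T$ is central in $C$, and $\bar C=C/T$ is unipotent. Let $\bar\phi\in V_r(\bar C)$ be the image of $\phi$.

\begin{lemma}\label{lem:image}
For a $C$-module $M$, the following are equivalent:
\[
\text{\rm(a) }\phi\in V_r(C)_M;\qquad
\text{\rm(b) }\bar\phi\in V_r(\bar C)_{M^T};\qquad
\text{\rm(c) }\Psi_C(\phi)\in|C|_M.
\]
\end{lemma}

\begin{proof}
Put $\beta=\phi(v)$. The Fitting decomposition for $\beta^2$ gives $kC=R'\times R''$, with $\beta$ nilpotent in $R'$ and invertible in $R''$. All generators of $P_r$ are nilpotent in $R'$. So $R'$ is the local factor belonging to the counit, that is, $R'=k\bar C$. Hence $M=M^T\oplus M''$, where $\beta$ is invertible on $M''$.

The $P$-module $M''$ is supported on the regular locus $v\ne0$ of the curve $\Spec P$. It has finite projective dimension, so (a) and (b) are equivalent.

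By Theorem \ref{thm:DK}(1) and Lemma \ref{lem:inflation}, condition (b) says that $\Psi_C(\phi)\in|C|_{M^T}$. It remains to prove that $\Psi_C(\phi)\notin|C|_{M''}$, and we may assume $M''\neq 0$. The odd element $\theta=\beta^{-1}$ of $\End(M'')$ is fixed by $C_\ev$, and
\[
\beta\cdot\theta=\beta\theta+\theta\beta=2\,\mathrm{id}.
\]
So $L=k\,\mathrm{id}\oplus k\theta$ is a submodule of $\End(M'')$ on which $T$ acts trivially. Up to parity, $\phi^*L\cong P/(u)$, which has projective dimension one. By Theorem \ref{thm:DK}(1), we get $\Psi_C(\phi)\notin|C|_L$. Finally, the map $M''\to L\otimes M''$, $m\mapsto\mathrm{id}\otimes m$, is split by evaluation. Therefore $|C|_{M''}\subset|C|_L$.
\end{proof}

\subsection{A description of support varieties}
\begin{theorem}\label{thm:variety}
The map $\Psi_G$ is a homeomorphism, and $\Psi_G^{-1}(|G|_M)=V_r(G)_M$ for every $G$-module $M$.
\end{theorem}

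\begin{proof}
Let $0\ne x\in|G|_M$. We claim that, for some $K$, there is $\phi'\in V_r(G_K)$ with
\begin{equation}\label{eq:claim}
\Psi_{G_K}(\phi')=x\quad\text{and}\quad\phi'\in V_r(G_K)_{\End(M_K)}.
\end{equation}

Let $Z$ be the union of $0$ and the orbit of $x$ under scaling. By (S3), choose $L$ with $|G|_{M\otimes L}=Z$. Then $M\otimes L$ is not projective. By Theorem \ref{thm:detection}, it remains non-projective on some quasi-elementary $E\subset G_K$. Write $\bar E=E/T$ for the elementary quotient, and choose
\[
0\ne x'\in|E|_{(M\otimes L)_K}\subset|E|_{M_K}.
\]
By (S2), the image of $x'$ is a nonzero point of $Z_K$. After scaling $x'$, we may assume that this image is $x$.

By Lemma \ref{lem:inflation} and Theorem \ref{thm:DK}(1), we have $x'=\Psi_{\bar E}(\bar\phi')$ for some $\bar\phi'\in V_r(\bar E)_{\End(M_K)^T}$. Proposition \ref{prop:lift} lifts $\bar\phi'$ to $\phi'\in V_r(E)$. Since $\End(M_K)^T$ is an $E$-summand of $\End(M_K)$, this $\phi'$ satisfies \eqref{eq:claim}.

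Take $M=k$. The claim shows that the fiber of $\Psi_G$ over each $x\ne0$ has a $K$-point, and hence a $k$-point. The trivial homomorphism maps to $0$. Together with \eqref{eq:injective}, this shows that $\Psi_G$ is bijective. It is a morphism of cones with $\Psi_G^{-1}(0)=\{0\}$, so it is finite. Hence it is a homeomorphism.

Now let $\phi\in V_r(G)$, with image $C$. If $\phi\in V_r(G)_M$, then $\Psi_G(\phi)\in|G|_M$ by Lemma \ref{lem:image} and (S2). Conversely, suppose that $x=\Psi_G(\phi)\in|G|_M$. If $x=0$, then $\phi$ is trivial and $M\ne0$, so $\phi\in V_r(G)_M$. If $x\ne0$, take $\phi'$ as in \eqref{eq:claim}. By \eqref{eq:injective} we have $\phi'=\phi_K$, so $\phi\in V_r(G)_{\End(M)}$. Lemma \ref{lem:image} gives
\[
\Psi_C(\phi)\in|C|_{\End(M)}=|C|_M,
\]
and a second application of that lemma gives $\phi\in V_r(G)_M$.
\end{proof}

\begin{corollary}\label{cor:tensor}
We have $|G|_{M\otimes N}=|G|_M\cap|G|_N$. For a subgroup $H\subset G$, the preimage of $|G|_M$ in $|H|$ is $|H|_M$.
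\end{corollary}

\begin{proof}
By Theorem \ref{thm:variety} we may work with rank varieties, for which the second statement is clear. Let $\phi\in V_r(G)_M\cap V_r(G)_N$. By Lemma \ref{lem:image} and Theorem \ref{thm:DK}(1), we have $\bar\phi\in V_r(\bar C)_{M^T\otimes N^T}$. As $M^T\otimes N^T$ is a $C$-summand of $M\otimes N$, it follows that $\phi\in V_r(G)_{M\otimes N}$. The other inclusion is in (S1).
\end{proof}

\begin{corollary}\label{cor:examples}
There are the following homeomorphisms.
\begin{enumerate}
\item If $G$ has height one and $\g=\Lie(G)$, then
\[
|G|\simeq\{(\alpha,\beta)\in\g_\0\times\g_\1\mid[\alpha,\beta]=0,\ \alpha^{[p]}+\tfrac12[\beta,\beta]=0\}.
\]
\item The variety $|GL_{m|n(r)}|$ is homeomorphic to the variety of commuting tuples $(\alpha_0,\ldots,\alpha_{r-1},\beta)$ in $\End(k^{m|n})$, with $\alpha_i$ even and $\beta$ odd, such that
\begin{equation}\label{eq:tuples}
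\alpha_0^p=\cdots=\alpha_{r-2}^p=0,\qquad\alpha_{r-1}^p+\beta^2=0.
\end{equation}
\item The variety $|Q(n)_{(r)}|$ is homeomorphic to the variety of commuting tuples of ordinary $n\times n$ matrices satisfying \eqref{eq:tuples}.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), note that $P_1$ is generated by the primitive elements $u$ and $v$. Part (2) follows from the description of $V_r$ in Theorem \ref{thm:DK}(2). For (3), recall that $Q(n)$ is the stabilizer in $GL_{n|n}$ of an odd automorphism of $k^{n|n}$. A homomorphism lands in $Q(n)$ exactly when the $\alpha_i$ and $\beta$ supercommute with this automorphism. Such matrices are determined by one $n\times n$ block each, and the relations hold blockwise.
\end{proof}

\subsection{Thick tensor ideals}\label{sub:ideals}
We need two further known results.

The first is the classification for an elementary supergroup scheme $\bar E$ \cite{BIKP21b}. It implies that, if $|\bar E|_M\subset|\bar E|_N$, then $M$ lies in the localizing subcategory generated by $N$ and $\Pi N$ in the stable category of all $\bar E$-modules.

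The second is the existence of idempotent modules \cite{Ri97,BF11}. Let $\langle N\rangle$ be the thick tensor ideal generated by a $G$-module $N$. There is a $G$-module $F$, usually infinite dimensional, such that a finite dimensional $M$ lies in $\langle N\rangle$ if and only if $F\otimes M$ is projective.

\begin{theorem}\label{thm:ideals}
Taking the union of projectivized supports gives a bijection from the thick tensor ideals of the stable category of finite dimensional $G$-modules to the specialization closed subsets of $\Proj H(G,k)$.
\end{theorem}

\begin{proof}
The map is surjective by (S3). If a closed set lies in a union of supports, then it lies in finitely many of them, as one sees from its generic points. So injectivity follows once we show that $|G|_M\subset|G|_N$ implies $M\in\langle N\rangle$.

Choose $F$ for $\langle N\rangle$ as above. Let $E\subset G_K$ be quasi-elementary, with elementary quotient $\bar E=E/T$. By Corollary \ref{cor:tensor} over $K$ and Lemma \ref{lem:inflation},
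\[
|\bar E|_{\End(M_K)^T}\subset|\bar E|_{\End(N_K)^T}.
\]
Inflation from $\bar E$ to $E$ preserves projectives. Hence the $\bar E$-modules $L$ for which $F_K\otimes L$ is projective over $E$ form a $\Pi$-stable localizing subcategory. It contains $\End(N_K)^T$, which is a summand of $N_K\otimes N_K^*$. It therefore contains $\End(M_K)^T$.

Now $M_K$ is an $E$-summand of $\End(M_K)^T\otimes M_K$. So $(F\otimes M)_K$ is projective over $E$. By Theorem \ref{thm:detection}, the module $F\otimes M$ is projective, and $M\in\langle N\rangle$.
\end{proof}

\section{Appendix}
This section proves the lifting result used for Theorem \ref{thm:variety}. We use the structure theory of finite commutative group schemes \cite{DG70}.

\subsection{Alternating pairings}
\begin{lemma}\label{lem:pairing}
Every alternating bihomomorphism $b:\Ga_{a(s)}\times\Ga_{a(s)}\to\Ga_m$ is trivial.
\end{lemma}

\begin{proof}
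We may assume $s\ge1$. The Verschiebung of $\Ga_{a(s)}$ is zero, so the Frobenius of its Cartier dual is zero. Any homomorphism from $\Ga_{a(s)}$ to this dual thus kills the image of Frobenius, which is $\Ga_{a(s-1)}$. Applying this in both variables, we see that $b$ factors through $\Ga_{a(1)}\times\Ga_{a(1)}$. There it has the form $\sum_{i<p}(cxy)^i/i!$ with $c\in k$. Since $p\ge3$, the condition $b(x,x)=1$ forces $c=0$.
\end{proof}

\subsection{Lifting homomorphisms from $P_r$}
\begin{proposition}\label{prop:lift}
Let $E$ be infinitesimal, and let $T\cong\mu_p^e$ be a central subgroup with $\bar E=E/T$ unipotent. Then $V_r(E)\to V_r(\bar E)$ is surjective.
\end{proposition}

\begin{proof}
Let $\bar\phi\in V_r(\bar E)$. The map $\Lie(E)_\1\to\Lie(\bar E)_\1$ is injective. It is bijective, as one sees from (F1) by comparing the powers of $2$ in $\dim kE=p^e\dim k\bar E$. Let $\beta\in\Lie(E)_\1$ be the lift of $\bar\phi(v)$.

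Let $P_r^\ev\subset P_r$ be the Hopf subalgebra generated by the $u_i$. Then $\bar\phi(P_r^\ev)=k\bar A$ for a commutative unipotent subgroup $\bar A\subset\bar E_\ev$. Its preimage $A\subset E$ is purely even.

We first show that $A$ is commutative. The group $\bar A$ fixes $\bar\phi(v)$, so $A$ fixes $\beta$ and $\beta^2$. The image of $\beta^2$ is $-\bar\phi(u)^p\in\Lie(\bar A)$, so $\beta^2\in\Lie(A)$. Thus $T$ and $\beta^2$ generate a central subgroup $Z\subset A$. The group algebra of $A/Z$ is a quotient of $P_r^\ev/(u^p)=k\Ga_{a(r)}$, so $A/Z\cong\Ga_{a(s)}$ for some $s$. The commutator defines an alternating bihomomorphism $A/Z\times A/Z\to T$. It is trivial by Lemma \ref{lem:pairing}.

Since $k$ is perfect, it follows that $A=T\times U$ with $U\cong\bar A$. So $\bar\phi|_{P_r^\ev}$ lifts to a Hopf algebra homomorphism $\phi_0:P_r^\ev\to kU$. The element $\phi_0(u)^p+\beta^2$ is primitive and maps to zero in $k\bar E$, so it lies in $\Lie(T)$. The $p$-map of $\Lie(T)$ is bijective. Choose $t\in\Lie(T)$ with
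\[
t^p=-\phi_0(u)^p-\beta^2.
\]

The element $u$ is primitive modulo $u_0,\ldots,u_{r-2}$. Hence there is a Hopf algebra homomorphism $\tau:P_r^\ev\to kT$ with $\tau(u)=t$ and $\tau(u_i)=0$ for $i<r-1$. The convolution product $\phi=\phi_0*\tau$ is again a Hopf algebra homomorphism lifting $\bar\phi|_{P_r^\ev}$. It satisfies $\phi(u)=\phi_0(u)+t$, and so $\phi(u)^p=-\beta^2$. As $\beta$ is primitive and commutes with $kA$, setting $\phi(v)=\beta$ extends $\phi$ to the required element of $V_r(E)$.
\end{proof}

\end{document}
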